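# STEADY EULER FLOWS SUPPORTED ON ARBITRARY KNOTS AND LINKS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every link in Euclidean $\mathbb R^3$ is, up to isotopy, the core of the support of a smooth steady solution of the Euler equations. The fluid is at rest outside a union of solid tori, and its closed flowlines are exactly their cores. The tubes are steered into arbitrary braids by a resonance among the stationary waves that they carry.

AMS classification: 35Q31, 76B47, 57K10, 37J40.

## 1. Introduction

Kelvin pictured an atom as a knotted vortex tube that persists by itself in an unbounded perfect fluid [Tho]. This raises the question of which knots occur in solutions of the steady Euler equations
$$u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0.\tag{1}$$
Etnyre and Ghrist [EG] realized all knots and links in one flow on $S^3$, using a metric adapted to the flow, and asked about the Euclidean metric. Their question led to the following result.

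**Theorem (Enciso and Peralta-Salas [EP1, EP2]).** *Every link in $\mathbb R^3$ is isotopic to a union of closed flowlines of a Beltrami field, and these may be taken to be cores of vortex tubes.*

A nonzero Beltrami field has infinite energy [Nad], so these knots are patterns in a flow that fills space. Self-contained flows also exist: Gavrilov [Gav] found smooth solutions of (1) with compact support, and others appear in [CLV, EF]. These are all axisymmetric, so their closed flowlines are torus knots. We show that compact support places no restriction on the knot type, even for the support itself.

**Main Theorem.** *For every smooth link in $\mathbb R^3$ there is a solution $u,p\in C_c^\infty(\mathbb R^3)$ of (1) whose support is a union of disjoint solid tori, with cores isotopic to the given link. The velocity has no zeros in the interior of the support. Each core is a closed flowline. The rest of the interior is foliated by tori, tangent to velocity and vorticity, on which the flow is linear with irrational slope.*

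The closest earlier result is due to Enciso, Peñafiel-Tomás and Peralta-Salas [EPP2]. Following the counterexamples to Grad's conjecture in [GLT], they construct smooth steady flows in solid tori of any knot type. Those flows do not vanish at the boundary and need a wall to confine them. Hölder continuous weak solutions of arbitrary topology are constructed in [EPP1]. As in [EPP2], we use a constant slope and obtain the knot as a closed braid near a multiply covered ring.

Without a wall, the shape of the tube cannot be prescribed. It obeys the equations of an elastic rod, and our approach is to give this rod internal structure. We design a tube that carries stationary helical waves of wave numbers $k$ and $2k$. Together they make the tube drift sideways. When the tube is bent into a large circle, the direction of the drift obeys the pendulum equation. Each full turn of the pendulum makes the tube hop along a semicircle, in front of or behind its other windings. A second pair of waves splits the separatrices, so that the hops can be scheduled at will.

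The reduction of a thin body to a rod follows Mielke [Mie], and chaotic rods go back to Mielke and Holmes [MH]. The final iteration uses ideas from [Zeh, LM]. The resulting tubes are very long and thin, and we make no claim about their stability.

## 2. Background

### 2.1 Fibred flows

Let $\mathcal T=\{r\le a\}\times\mathbb R/L\mathbb Z$, with cylindrical coordinates $(r,\theta,z)$. Put
$$\psi=r^2/2,\qquad x=a^2/2-\psi,\qquad V=\partial_\theta+\partial_z .$$
The level sets of $\psi$ are the *leaves*, and $x=0$ is the *edge*. Tensors decompose into modes $e^{i(m\theta+kz)}$, on which $\mathcal L_V$ acts by $i\omega$, where $\omega=m+k$. Angle brackets denote means. We always take $L/2\pi\in\sqrt2+\mathbb Z$. Then $V^{-1}$ exists on tensors of zero mean, at the cost of one angular derivative and a factor $L$.

Given $\rho(\psi)$, an embedding $X:\mathcal T\to\mathbb R^3$ and a function $q$, define the *residual*
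$$\mathcal E=V^2X\cdot dX+\rho^{-1}d(\rho q),\qquad j=\det DX-1.\tag{2}$$
If it vanishes, then $u\circ X=\sqrt\rho\,VX$ and $p\circ X=\rho q$ solve (1) on $X(\mathcal T)$.

**Definition 2.1.** A smooth profile $\rho(\psi)$ is *admissible* if it is positive except for a double zero at the edge, and
$$\mathcal D:=-2-\frac{(1+r^2)\rho'}{2\rho}>\frac14,\qquad \int\rho(1-\psi)\,d\psi=0 .$$
Here $\rho'=d\rho/d\psi$. We call the integral the *force*. It equals $\frac12\int r^3\rho(2\mathcal D-1)\,dr$.

### 2.2 The straight tube

For every profile, $X=\mathrm{id}$ and $(\rho q)'=\rho$ give a solution on the infinite cylinder. A volume-preserving displacement $\xi$ enters the second variation of $\frac12\int\rho|VX|^2$ only through $W=[V,\xi]$ and $\eta=d\psi(\xi)$. These satisfy
$$\operatorname{div}W=0,\qquad W^\psi=V\eta,\qquad \eta=-\textstyle\int_0^\psi W^z\ \text{ on modes with } m=0.\tag{3}$$
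The second variation is $B_0=\int\rho(|W|^2+4W^\theta\eta)-\rho'\eta^2$. Completing the square,
$$B_0=\int\rho\Big(\Big|W+\frac{2\eta V}{1+r^2}\Big|^2+\frac{2\mathcal D\eta^2}{1+r^2}\Big)+\mathcal C,\qquad \mathcal C=\int\frac{4\rho}{1+r^2}(W^\theta-W^z)\eta .\tag{4}$$
The first integral is comparable to the *energy* $\|\xi\|^2=\int\rho|W|^2+|\rho'|\eta^2$.

A mode is *degenerate* if the Euler–Lagrange equations of $B_0$, subject to (3), have a nonzero solution of finite energy in that mode. Such a solution is a *neutral wave*. If $\omega=0\ne m$, then (3) gives $\mathcal C=0$, so the mode is nondegenerate. For the other modes we use the following formula.

**Theorem 2.2 (Newcomb [New]).** *Minimizing $B_0$ with $\mathsf u=\eta/r$ fixed gives $\int(\mathsf f|\mathsf u_r|^2+\mathsf g|\mathsf u|^2)\,dr$, where, with $s=k^2r^2$,*
$$\mathsf f=\frac{r^3\rho\,\omega^2}{s+m^2},\qquad \mathsf g=r\rho\,\frac{\omega^2[(s+m^2-1)(s+m^2)+2s]-4ms\omega+2s(s+m^2)\mathcal D}{(s+m^2)^2}.$$

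For $m=0$ we get $\mathsf f=r\rho$ and $\mathsf g=r\rho(k^2+r^{-2}+2\mathcal D)>0$, also when $k=0$. For $|m|\ge2$ and $s>0$, the numerator of $\mathsf g$ has negative discriminant in $\omega$, because $(s+m^2)^2\ge4m^2s$ and $\mathcal D>1/4$. Positivity at $s=0$ is clear. So only $m=\pm1$ can be degenerate.

For $m=1$ we have $\mathsf g\geq0$ unless $1/8<\omega<4/3$. The degenerate values of $k$ are the zeros of the analytic Wronskian $E(k)$ of the solutions of
$$(\mathsf f\mathsf u_r)_r=\mathsf g\mathsf u\tag{5}$$
that are regular at the axis and at the edge. One zero is $k_0=0$, with the translation $\mathsf u=1$. Since
$$\mathsf g=k^2r^3\rho\big(2\mathcal D-1+2k+O(k^2(1+r^2)\mathcal D)\big)\tag{6}$$
and the force vanishes, this zero has order exactly three. The other zeros $k_1,\dots,k_n$ are the *roots*.

### 2.3 Excursions of a pendulum

The separatrices of $\varphi''=\sin\varphi$ are $\varphi_\pm(s)=\pm4\arctan e^s$. They satisfy
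$$\int_{-\infty}^s(e^{i\varphi_\pm}-1)=-2(1+\tanh s)\pm2i\operatorname{sech}s .\tag{7}$$
These are the two semicircles from $0$ to $-4$.

**Theorem 2.3 (Melnikov, Birkhoff–Smale; see [HM, Mos]).** *Consider a Hamiltonian perturbation of size $\varepsilon$ of this pendulum times a rotor with nonzero frequency and twist. Suppose that the Melnikov function has a simple zero on each separatrix. For small $\varepsilon\neq0$, the hyperbolic orbit near $\varphi=0$ has homoclinic orbits $O(\varepsilon)$-close to both separatrices, transverse in its energy level. Any finite cyclic sequence of these excursions, separated by any sufficiently large numbers of turns near the hyperbolic orbit, is followed by a hyperbolic periodic orbit. The approach to the hyperbolic orbit between excursions is exponential, uniformly and differentiably in the energy and in small changes of the Hamiltonian.*

## 3. A tube with resonant waves

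**Lemma 3.1.** *There is an admissible profile with the following properties.*

1. *The roots are simple, $k_2=2k_1$ and $k_4=2k_3$. The numbers $k_1,k_3$ can be taken as small as we wish.*
2. *The numbers $1,k_1,k_3,k_5,\dots,k_n$ are rationally independent. So are the numbers $\lambda_j=|k_j|(1+(1+k_j)^{-2})^{1/2}$, $1\le j\le n$.*
3. *Perturbations supported in $0<r<a$ vary the force and the roots independently.*
4. *On some interval $\mathcal I$, $\rho$ equals $\rho_*=(1+r^2)^{-5/2}$.*

*Proof:* The function $\rho_*$ has $\mathcal D=1/2$, zero force and $2\int r^3\rho_*\,dr=4/3$. The function $(1+r^2)^{-7/3}$ has $\mathcal D=1/3$ and negative force. Cut it off by a nonincreasing factor, at a radius that makes the force zero. Scale the result $\rho_c$ so that $2\int r^3(\rho_c+\rho_*)\,dr=\sqrt2$. For large $\Lambda$ put
$$\rho=\rho_c+\rho_*\Big(1+\sum_{i=0}^4s_i\gamma_i(r/\Lambda)\Big)c(r/\Lambda^2).$$
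Here $c$ is nonincreasing, equals $1$ on $[0,1]$ and has a double zero at $2$. The $\gamma_i\in C_c^\infty(1,2)$ satisfy $\int\gamma_i\varrho^{-2}d\varrho=0$. The force is $O(\Lambda^{-2})$, and we cancel it with a multiple of a fixed bump function.

Write $r=\Lambda\varrho$ and $k=-\varkappa/\Lambda$ with $\varkappa>0$. For $s_i=0$, equation (5) tends to
$$\Big(\frac{\mathsf u_\varrho}{\varrho^2(1+\varkappa^2\varrho^2)}\Big)_\varrho=\frac{2\varkappa^4\mathsf u}{(1+\varkappa^2\varrho^2)^2},$$
which has the decaying solution
$$\mathsf u_\varkappa=e^{-\sqrt2\varkappa\varrho}(1+\sqrt2\varkappa\varrho+\varkappa^2\varrho^2).$$

The solution regular at the axis satisfies $\mathsf f\mathsf u_r=\int_0^r\mathsf g\mathsf u$. By (6), for small $\varrho$,
$$\mathsf u=1+O(\varrho^3)+o(1),\qquad \Lambda^3\mathsf f\mathsf u_r=-\sqrt2\varkappa^3+O(\varrho)+o(1).$$
It therefore converges to $\mathsf u_\varkappa$ on $\varrho\le1$. On $\varrho\ge2$ we have $\mathsf g>0$, so the solution regular at the edge decreases in modulus. It converges there to a multiple of $\mathsf u_\varkappa$.

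Thus the normalized Wronskian has a limit $E_\infty(\varkappa;s)$ with $E_\infty(\varkappa;0)\equiv0$. For nearby complex $\varkappa$, the real parts of $\mathsf f$ and $\mathsf g$ remain positive on $\varrho\ge2$. The Wronskians are then locally bounded, so their derivatives converge too.

A perturbation $\delta\rho$ changes the form, evaluated on a solution, by $\int\delta\rho\,e\,d\psi$, where
$$e=|W|^2+4\operatorname{Re}W^\theta\bar\eta+(|\eta|^2)' .$$
In the limit, $e=e_\varkappa$ is $e^{-2\sqrt2\varkappa\varrho}$ times a nonzero rational function. Fix four distinct numbers $\varkappa_1,2\varkappa_1,\varkappa_3,2\varkappa_3$. The corresponding functions $e_\varkappa$ and $\partial_\varkappa e_\varkappa$, and the powers of $\varrho$, are independent by their behaviour at infinity.

We can therefore choose the $\gamma_i$ so that, at these four points, $s_1,\dots,s_4$ vary the values of $E_\infty$ independently, while $\partial_{s_0}E_\infty=0\ne\partial_\varkappa\partial_{s_0}E_\infty$. For small $s_0\ne0$ and then large $\Lambda$, the implicit function theorem gives four simple roots in the required ratios.

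To prove (3), note that $\rho$ is algebraic on two intervals, with continuations for which $\mathcal D$ tends to $\mathcal D_\infty=1/2$ and $1/3$ respectively. Continue a neutral wave from either interval to $r=\infty$. Then
$$e\sim2r\mathsf u\mathsf u_r,\qquad \log|e|=\pm2\lambda r+o(r),\qquad \lambda^2=k^2+2\mathcal D_\infty k^2/\omega^2 .$$
The rate $\lambda$ increases with $|k|$ on each side of $0$. In a linear relation among the $e$'s and $1-\psi$, the largest rate must occur twice, for both values of $\mathcal D_\infty$. The two extreme roots involved would then have equal $k^2$ and equal $\omega$, which is impossible.

Hence the force, and the values of $E$ at its roots, can be varied independently. This can be done while leaving subintervals of both intervals untouched. By Sard's theorem we make the other roots simple, keeping the first four fixed. The same argument then applies to the new roots. A generic choice of $k_1,k_3,k_5,\dots$ gives (2), since $\lambda(k)$ and $\lambda(2k)$ are independent analytic functions vanishing at $0$. $\square$

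We flatten the edge by using
$$\rho_h=\rho\,\exp\big(-(h/x)^{1/5}\big),$$
with a small correction from (3) that restores the force and the roots. We also add $\sum t_j\rho_j$, where the bump functions $\rho_j$ have zero force and move the roots independently. The resulting profile is again written $\rho$.

Next we bend the tube. Let $R(z)\in SO(3)$ have body angular velocity $(\kappa(z),\tau)$, and let $\gamma'=(1+\sigma)Re_3$, with $\sigma,\tau$ constant. We identify the normal plane with $\mathbb C$ by $e_1=1$, $e_2=-i$. Set
$$Y=\gamma+R\,\big((r\cos\theta,r\sin\theta,0)+w\big),\qquad v=J^{-1}(\partial_z+b\,\partial_\theta),$$
where $J$ and $b$ depend on $(\psi,z)$. We wish to solve
$$\det DY=J,\qquad \rho\,v^2Y\cdot dY+d(\rho q)=0,\tag{8}$$
$$\langle vY\cdot\partial_\theta Y\rangle_\theta=\Gamma(\psi),\qquad \langle\tfrac12|vY|^2+q\rangle_\theta=\mathcal B(\psi).\tag{9}$$
The derivatives of (9) along $v$ are the $\theta$-averaged tangential components of (8).

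If $J$ and $b$ have mean $1$ on each leaf, the coordinates
$$\tilde z=\int_0^zJ,\qquad \tilde\theta=\theta+\int_0^z(J-b)\tag{10}$$
turn $v$ into $V$ and $Y$ into a solution $X$ of (2).

Introduce complex amplitudes $y_0=\kappa,y_1,\dots,y_n$. A monomial $y^\alpha\bar y^\beta$ has *type*
$$(m,k)=\sum_j(\alpha_j-\beta_j)(1,k_j).$$
For each nonconstant monomial of type $(0,0)$, introduce a variable of the same degree that stands for its mean in $z$. These variables, together with $\sigma,\tau,t$, are the *parameters*.

**Proposition 3.2.** *There are formal series $w,q,J,b,\Gamma,\mathcal B,f$ in $y,\bar y$ and the parameters, starting from the straight tube, such that $y'=f$ implies (8) and (9). They have the following properties.*

- *$f_j=ik_jy_j+\cdots$ contains only monomials of type $(1,k_j)$.*
- *$J$ and $b$ contain only monomials of type $(0,0)$, and become $1$ when these are replaced by their means.*
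- *$\Gamma$ and $\mathcal B$ depend only on $\psi$ and the parameters.*
- *The coefficients are smooth for $r<a$ and Lipschitz up to the edge, with $\rho'q/\rho$ bounded. These bounds are uniform in $h$, and the coefficients converge as $h\to0$.*

*Proof:* We induct on the degree. The coefficient of a monomial of type $(m,k)$ must solve the linearized equations of the straight tube in that mode, with a known source. By Lemma 3.1(2), $\omega\ne0$ unless $(m,k)=(0,0)$. The linearized equations reduce to the Sturm–Liouville problem of Theorem 2.2, so the Fredholm alternative applies.

If the mode is nondegenerate and nonzero, we solve for $w$ and $q$.

For a nonconstant monomial of type $(0,0)$, we take $w$ radial and use $J,b$ as the tangential unknowns, with (9) as the tangential equations. This is the nondegenerate problem $m=k=0$.

For a monomial in the parameters alone, the mean condition prescribes $J$ and $b$. Radial integration gives $w$ and $q$, and (9) defines $\Gamma$ and $\mathcal B$.

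For type $(1,k_j)$, the coefficient in $f_j$ is an additional unknown. For $j\ge1$, it multiplies the $k$-derivative of the linearized operator applied to the neutral wave. This is not in the range, because the root is simple. For $j=0$, a curvature $e^{ikz}$ corresponds to a displacement of size $k^{-2}$, so the same conclusion follows from the triple zero of $E$. The linear terms are the neutral waves and the response to constant curvature. The latter exists because $E$ vanishes to third order.

At the axis the equations are elliptic in the cross-section. For $\omega\ne0$ they determine the divergence and curl of $W$. For the zero mode they give a radial Laplace equation in $\mathbb R^4$ for $\eta/\psi$. So the solutions are smooth there.

Near the edge, the tangential unknowns are eliminated algebraically. What remains expresses $\eta'$ and $\rho^{-1}(\rho q)'$ through bounded terms. Since $\rho$ is log-concave there, the operator $\mathcal Hg=\rho^{-1}\int_0^x\rho g$ satisfies
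$$|\mathcal Hg|\le x\sup|g|,\qquad |\rho'\rho^{-1}\mathcal Hg|\le\sup|g|.\tag{11}$$
It converges on $L^\infty$ as $h\to0$. The integral equations are thus contractions near the edge, uniformly in $h$. The sources retain the required regularity, since the tangential equations contain no radial derivatives and the others contain only first derivatives. $\square$

The vector field $f$ commutes with the torus $\mathbb T\cong T^{n-2}$ that acts by $y_j\mapsto e^{is_j}y_j$, where $s_0=0$, $s_2=2s_1$ and $s_4=2s_3$.

Truncate all series at a large degree $N$. Take $h=e^{-1/\delta}$, $L=\ell\delta^{-3}$ and $Z=\delta^3z$, and scale
$$y_j=\delta\,(a_j^2+\delta I_j/\mu_j)^{1/2}e^{i(\vartheta_j+\tilde k_jz)},\qquad \kappa=\delta^3K,$$
$$\tau=\delta^3\hat\tau,\qquad\sigma=\delta^2\sigma_*+\delta^3\hat\sigma,\qquad t=\delta^2t_*+\delta^3\hat t .$$
Here $a_j>0$, and the constants $\mu_j\ne0$ are defined below. The vector $\tilde k\in(2\pi/L)\mathbb Z^n$ is tangent to $\mathbb T$ and within $O(1/L)$ of the roots. Put
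$$D_1=a_1^2a_2e^{i(2\vartheta_1-\vartheta_2)},\qquad D_2=a_3^2a_4e^{i(2\vartheta_3-\vartheta_4)}.$$

**Lemma 3.3.** *Given $d\in\mathbb R^n$, one can choose $\sigma_*,t_*$ and a bounded $\hat t$ so that $y'=f$ converges, with derivatives, as $\delta\to0$ to*
$$\begin{aligned}K_Z&=i(\hat\tau-\hat F/M)K,\qquad I_Z=\partial_\vartheta\mathcal V,\\ \vartheta_Z&=\mathsf G(I-\langle I\rangle)+\hat{\mathsf G}\langle I\rangle+d+(\text{terms linear in }\langle\hat F\rangle,\hat\tau),\end{aligned}\tag{12}$$
*where*
$$\mathcal V=\operatorname{Re}(\nu_1D_1\bar K+\nu_2D_2\bar K+\nu_3D_1\bar D_2).$$
*Here $M>0$ and $\mathsf G$ is symmetric. The scaled axial force $\hat F$ is constant along solutions, and its mean may replace $\hat\sigma$ as a parameter. The axial torque is $M+o(1)$, and the transverse torque is*
$$M_\perp=\delta^3(\nu_1D_1+\nu_2D_2+\mathrm{const}\cdot K+o(1)).\tag{13}$$

*Proof:* Equations (8) and (9) are the Euler–Lagrange equations of the density
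$$\int\rho\Big(\tfrac12J|vY|^2+q(\det DY-J)-\Gamma b+\mathcal BJ\Big)d\psi\,d\theta .$$
Substitute the series, allowing the frame arbitrary angular and linear body velocities $(\Omega,U)$, independent of $y$. Average over $\mathbb T$. This gives a Lagrangian $\mathscr L(y,y',\Omega,U)$. Formal solutions are stationary under all variations, so they satisfy its Euler–Lagrange equations.

In particular, the force $\mathbf F=\partial_U\mathscr L$ and the torque $\mathbf M=\partial_\Omega\mathscr L$ obey Kirchhoff's equations
$$\mathbf F'+\Omega\times\mathbf F=0,\qquad\mathbf M'+\Omega\times\mathbf M+U\times\mathbf F=0.$$
Their transverse parts read
$$F_\perp'=i\tau F_\perp-i\kappa F_3,\qquad(1+\sigma)F_\perp=M_3\kappa-iM_\perp'-\tau M_\perp.\tag{14}$$
On the straight tube $\mathbf F=0$, $M_3=M:=\int\rho r^2$, and $\partial F_3/\partial\sigma=\int\rho(1+r^2)>0$.

Let $A_j=y_je^{-ik_jz}$ for $j\ge1$. Give $A_j$ weight $1$, give $\sigma,\tau,t$ weight $2$, and give $\kappa$ weight $3$. Then $A_j'$ has weight at least $3$, and its part of weight $3$ is a multiple of $A_j$. Comparing weights in (14) shows that $\kappa'$ has weight at least $5$.

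The Lagrangian is invariant under $\mathbb T$ and under rotation of the normal plane. Its terms of lowest weight containing the $A_j'$ are $\sum\mu_j\operatorname{Im}(\bar A_jA_j')$, with $\mu_j\ne0$ because the roots are simple. Up to weight $6$, the only terms depending on the undifferentiated phases are those in $\mathcal V$. In these, $\kappa$ enters only through $\Omega$, by the part of weight $3$ of the Euler–Lagrange equation for $y_0$. This gives (13).

Choose $\sigma_*$ and $t_*$ to cancel the terms of order $\delta^2$ in $F_3$ and in the frequencies of the $A_j$. Choose $\hat t$ to cancel $\tilde k-k$ and produce $d$. Varying the phases and moduli of the $A_j$ gives the equations for $I$ and $\vartheta$, with $\mathsf G$ a Hessian. Finally, (14) gives the equation for $K$, and $F_3'=O(\delta^9)$. $\square$

Let $\mathsf S$ be the $2\times2$ matrix of $\mathsf G$ on the vectors $(2,-1,0,\dots)$ and $(0,0,2,-1,0,\dots)$.

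**Lemma 3.4.** *The profile can be chosen, retaining (1)–(3) of Lemma 3.1, so that none of*
$$\nu_1,\quad\nu_2,\quad\det\hat{\mathsf G},\quad\det\mathsf S,\quad\mathsf S_{11},\quad\mathsf S_{12},\quad\mathsf S_{11}-\mathsf S_{12}$$
*vanishes.*

*Proof:* These numbers depend on the expansion through degree three. Over $\mathcal I$, describe each leaf as a radial graph, and let $P$ be its pressure minus that of the straight tube. The tangential equations say that the leaf carries an invariant torus of a particle moving in the potential $P/\rho$. Solve them formally, leaf by leaf.

What remains is a first-order system in $\psi$. The invariant density of the torus gives the spacing of the leaves, and the normal acceleration gives $\partial_\psi P$. This system contains no derivative of $\rho$. Through degree three it involves $\rho$ only through $\rho,\rho^{-1},\rho^{-2},\rho^{-3}$. The last power occurs only in the part of the density that is cubic in $P/\rho$.

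Perturb $\rho$ on a subinterval of $\mathcal I$, restoring the force and the roots elsewhere. By the preceding paragraph, our seven numbers are analytic functions of the perturbation on a ball in the *supremum* norm. It suffices to show that none vanishes identically on this ball. Their product is then nonzero at arbitrarily small multiples of one smooth perturbation. Such multiples preserve admissibility and create no new roots.

Take perturbations that oscillate faster and faster. By averaging for linear ordinary differential equations, the numbers converge to those of the system in which the four powers of $\rho$ are replaced by their local averages. Near a fixed small nonconstant oscillation, these four averages can be varied independently. We vary only the average of $\rho^{-3}$, by a function $g(\psi)$.

The solutions of degree one and two do not change. By the solvability condition, the $(i,j)$ entries of $\mathsf G$ and $\hat{\mathsf G}$ change by integrals $\int g\,C(r)|P_i|^2|P_j|^2d\psi$. The number $\nu_1$ changes by $\int g\,C(r)P_1^2\bar P_2\bar P_0\,d\psi$, and $\nu_2$ likewise. Here $P_j$ is the coefficient of $y_j$ in $P$, and each $C$ is a rational function.

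**Claim 1:** *$C\not\equiv0$ for the diagonal of $\hat{\mathsf G}$, for $\mathsf G_{ij}$ with $i,j\le4$, and for $\nu_1,\nu_2$.*

*Proof of Claim 1:* The leading term of $C$ as $r\to0$ is that for the equation $\ddot\theta=-r^{-2}\partial_\theta(P/\rho)$, with $z$ as time. Write the potential along an unperturbed orbit as $\mathsf w+\bar{\mathsf w}$, where $\mathsf w=\sum\mathsf w_je^{i(1+k_j)z}$, and let $\mathsf v=-\partial^{-2}\mathsf w$. The invariant density is the derivative of the averaged action with respect to the potential.

The first Lindstedt correction is $r^{-2}(i\mathsf v-i\bar{\mathsf v})$. Eliminating the second correction gives the quartic part of the averaged action, up to the factor $r^{-6}$:
$$\langle|\mathsf v|^2\operatorname{Re}\bar{\mathsf w}\mathsf v\rangle-\langle|\partial^{-1}(\mathsf w\mathsf v)|^2\rangle-2\langle(\operatorname{Im}\dot{\mathsf v}\bar{\mathsf v})^2\rangle .$$
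This holds at fixed circulation, as needed for $\mathsf G$ and the $\nu_i$. As $k_1,\dots,k_4\to0$, its coefficients tend to those of $-\frac54\langle|\mathsf w|^4\rangle$, which are nonzero.

For $\hat{\mathsf G}$ the frequency is fixed instead, which removes the mean from $\operatorname{Im}\dot{\mathsf v}\bar{\mathsf v}$. A single wave then gives $\frac34|\mathsf w_j|^4(1+k_j)^{-6}$. $\square_1$

**Claim 2:** *No $P_j$ vanishes identically on $\mathcal I$. The products $|P_i|^2|P_j|^2$, $1\le i\le j$, are independent over the rational functions.*

*Proof of Claim 2:* For $j\ge1$, the continuation to infinity satisfies $P_j\sim\rho r\mathsf u_j$. It has exponential rate $\pm\lambda_j$, and Lemma 3.1(2) applies.

For $j=0$, the tube inside a leaf carries the axial force $2\pi\int_0^\psi\rho(1-\psi)$, relative to the pressure on that leaf. This is not identically zero. When the tube is bent, it must be balanced by $P_0$. $\square_2$

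The finitely many independence relations that we use persist under a small oscillation. We can therefore change either $\nu_i$, or any single pair $\mathsf G_{ij}=\mathsf G_{ji}$ with $i,j\le4$. We can also change $\hat{\mathsf G}$ by multiples of the identity. So none of the seven numbers vanishes identically. $\square$

## 4. A braided approximate flow

We draw closed braids about a vertical axis, as points moving in a meridional plane. A *hop* lowers one point by $4$ along a semicircle, to its left or to its right.

**Lemma 4.1.** *Every link is isotopic to a closed braid of the following form. Each component has $n_0$ strands and makes $n_*$ hops. The hops take place in disjoint short intervals of the angle. At all other angles the strands lie on one vertical line and rise at the rate $4n_*/n_0$ per turn.*

*Proof:* By Alexander's theorem and stabilization, the link is a closed braid with $c$ components of $n_0$ strands each. Work in the rising frame. Give the $i$th strand of the $l$th component an initial height congruent to $4(i+l/c)/n_0$ modulo $4$, with the heights in the order required by the braid. The residues are distinct, so hops never cause collisions.

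To cross two adjacent strands, first lower the strands beneath them, starting from the bottom. Then let the upper strand hop past the lower one on the required side. Do this for each letter of the braid word.

Finally choose a large $n_*\equiv1\pmod{n_0}$. Lower each strand, starting from the bottom, to the initial height of its successor minus $4n_*/n_0$. The residues allow this. Summing the descents shows that each component has made $n_*$ hops. $\square$

From now on we treat one component at a time. We seek $\ell$-periodic solutions of (12) whose frames close up.

**Lemma 4.2.** *There are such solutions in which the core is an $n_0$-fold circle and $\arg D_1$ makes the excursions of Theorem 2.3, with prescribed signs and approximately prescribed positions. The linearized problem, in the unknowns $(K,I,\vartheta,\hat\sigma,\hat\tau)$, has a kernel of dimension $n$ and a cokernel of dimension $n+4$.*

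*Proof:* Take $K=2\pi n_0/\ell$, $\hat F=\hat\tau=0$, $\langle I\rangle=0$, and $a_j=1$ for $j\ne4$. The angles $\varphi_i=\arg(\nu_iD_i\bar K)$ obey the Hamiltonian system $\varphi_{ZZ}=\mathsf S\nabla\mathcal V$, with
$$\mathcal V=|\nu_1|K\cos\varphi_1+a_4|\nu_2|K\cos\varphi_2+a_4|\nu_3|\cos(\varphi_1-\varphi_2+\mathrm{const}).$$
Put $a_4=\varepsilon K$ if $\nu_3\ne0$, and $a_4=\varepsilon$ otherwise. Use the time $s=|\mathsf S_{11}\nu_1K|^{1/2}Z$. The system then extends smoothly to $K=0$.

At $\varepsilon=0$ it consists of the pendulum in $\varphi_1$, shifted by $\pi$ if necessary, and the rotor $\varphi_2-\beta\varphi_1$, where $\beta=\mathsf S_{12}/\mathsf S_{11}$. The rotor has nonzero twist because $\det\mathsf S\ne0$.

At $K=0$ the Melnikov functions are sinusoids. Their amplitudes are nonzero multiples of the Fourier transform of $\beta'\varphi_\pm'e^{i\beta'\varphi_\pm}$ at the rotor frequency, where $\beta'$ is $\beta$ or $\beta-1$. Since $\beta'\ne0$, both amplitudes are nonzero for a generic frequency.

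Fix a small $\varepsilon$. Theorem 2.3 gives periodic orbits with the required excursions and an arbitrarily large period $T$. The condition $\ell K=2\pi n_0$ reads $T\sqrt K=\mathrm{const}$, and is met by the intermediate value theorem.

In $C^1$ as a function of the energy, $T$ is the number of turns times the period of the hyperbolic orbit, plus $O(1)$. Its derivative is therefore nonzero. With hyperbolicity, this shows that the only periodic solutions of the linearized $\varphi$-system are multiples of $\varphi_Z$.

Since $\mathsf S$ is invertible, $\nabla\mathcal V$ has mean zero, so $I$ is periodic. We choose $d\in(2\pi/\ell)\mathbb Z^n$ to match the winding of $\varphi_1$ and $\varphi_2$.

Now consider an element of the kernel. The limiting core is a helix, of curvature $|K|$ and torsion proportional to $\hat F$. Closure forces the variations of $|K|$ and $\hat F$ to vanish, and periodicity of $K$ does the same for $\hat\tau$. This leaves the constant phase of $K$.

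After subtracting a translation in $Z$, the variation of $\varphi$ vanishes. That of $I$ is then constant, and it is zero because $\hat{\mathsf G}$ is invertible and $\vartheta$ is periodic. What remains is tangent to $\mathbb T$. So the kernel has dimension $1+1+(n-2)=n$.

There are two scalar unknowns and six closing conditions, so the index is $-4$. $\square$

Call a quantity *polynomially bounded* if it is $O(\delta^{-C})$, and *negligible* if it is $O(\delta^{N-C})$. The exponents $C$ never depend on $N$.

**Proposition 4.3.** *For small $\delta$, each component has an approximate solution $(X_0,q_0)$, analytic in the angles, with negligible residual. The images can be arranged to be disjointly embedded solid tori forming the given link. The linearization of $y'=f$, with a forcing $e$ and a closed frame, is solvable with polynomial bounds for $e$ in a subspace of codimension at most $n+4$.*

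*Proof:* Noether's theorem for $\mathscr L$ gives quantities conserved up to negligible errors. After subtracting functions of the parameters and rescaling, the following $n+4$ of them converge to integrals of (12). We denote them by $H_a$.

(i) The $n-2$ momenta of $\mathbb T$. They tend to independent linear functions of $I$.

(ii) Five components of the force and torque in space, omitting the torque about the axis of the circle. Their limiting $K$-derivatives along the circle are given by the normal components of five Killing fields, and are independent.

(iii) The quantity $H-(1+\sigma)\mathbf M\cdot\mathbf F/M_*$, where $H$ is the energy in the variables $A_j$, and $M_*$ is the value of $M_3$ at a reference point with $I=0$. The only term of $H$ that varies by more than $O(\delta^6)$ is $(1+\sigma)F_3$, and the subtraction cancels it. The limit depends on $\vartheta$ through $-\mathcal V$.

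Only (iii) depends on $\vartheta$, and (i) does not depend on $K$. So the gradients $e_a$ of these limits, taken along the limit solution, are independent.

The six closing conditions are independent as functions of $(K,\hat\tau)$. The functionals $e\mapsto\int dH_a(e)$ annihilate the forcings that can be solved. By Lemma 4.2, the $e_a$ therefore span a complement of the range.

The implicit function theorem now solves the scaled equation with a forcing $\sum c_ae_a$ and a closed frame. The solution is analytic in $Z$ and converges to the limit solution. Integrating $dH_a/dZ$ over a period shows that the $c_a$ are negligible. The statement about the linearization follows by perturbation from the limit.

On this solution $J-1$ and $b-1$ are $O(\delta^3)$ and depend on $z$ only through $Z$. So (10) has bounded derivatives, and it defines $X_0$.

It remains to find the shape of the core. Put the origin on the central axis of the conserved force and torque, and call this axis vertical. In the conserved torque $R\mathbf M+\gamma\times R\mathbf F$, the second term is then azimuthal. So the meridional part of $R\mathbf M$ is a constant vertical vector, up to a negligible error.

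Let $\mathsf P\in\mathbb C$ be the meridional position of $\gamma$, with height as its real part. By (13), for suitable orientations,
$$\frac{d\mathsf P}{ds}=\Lambda\big(e^{i\varphi_1}+O(\varepsilon)\big)+\mathrm{const}+o(1),$$
where $\Lambda$ is a fixed positive multiple of $T$.

The $O(\varepsilon)$ term is a smooth function of the state. Between excursions the orbit is exponentially close to one periodic orbit, and $\mathsf P$ is periodic. By (7), $\mathsf P/\Lambda$ is therefore within $O(\varepsilon)+o(1)$ of a sequence of $n_*$ hops plus the drift $4n_*s/T$, uniformly in $T$.

Use the same $L$ for all components, and periods $T$ that differ by $O(1)$. Rigid motions and dilations by $1+o(1)$ then arrange the cores as in Lemma 4.1. Choose $\varepsilon$ small, then $T$ large, then $\delta$ small. The strands are at mutual distance comparable to $\Lambda$, while the tubes have radius $a+O(\delta)$. $\square$

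## 5. A compactly supported flow with all knots

Acting by $\mathbb T$ gives a family of approximate solutions with the same core $\gamma$. We correct them all at once, allowing $n+4$ artificial forces, and then remove these forces by choosing the member of the family.

Fix a small $r_1$. Call $r\le r_1$ the *inner* region and $r\ge r_1$ the *outer* region. For $(X,q)$, the norm $\|\cdot\|_l$ is the sum of the inner $H^{l+4}$ norm, the global Lipschitz norm, and $\sup|\rho'q/\rho|$. For the residual we use the inner $H^{l+4}$ norm and, in the outer region, the Lipschitz norm of the tangential part of $\mathcal E$ and the supremum norm of the rest. All norms include a supremum over complex translations of $\theta$, $z$ and the parameter in $\mathbb T$, within a strip of width $\varsigma$.

**Lemma 5.1.** *Near $X_0$, variations $(\delta X,\delta q)$ correspond to pairs $(\xi,\pi)$ in such a way that the linearizations of $j$ and $\rho\mathcal E$ are*
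$$\operatorname{div}\xi,\qquad\mathcal L_V(\rho W^\flat+\rho\eta\zeta)-(\rho\zeta(W)+Q\eta)\,d\psi+d(\rho\pi).\tag{15}$$
*The errors are bilinear in the residual and the variation. They lose finitely many angular derivatives, and lose radial derivatives only in the inner region.*

*Here $\flat$ refers to a metric $G$. At $X_0$, in the coordinates of $Y$, the coefficients $G$, $\zeta$, $Q/\rho'$ can be taken within $O(\delta)$ of the Euclidean metric, $c\,d\theta$ and $-1$, where $c=2+O(\delta)$ is constant.*

*Proof:* Near the axis write $\delta X=DX\,\xi$ and $\rho\pi=\rho\,\delta q-\xi(\rho q)$. Let $G$ be the induced metric, $\alpha=VX\cdot dX$ and $\mathsf a=V^2X\cdot dX$. Then $\delta j=\operatorname{div}((1+j)\xi)$ and
$$\delta(\rho\mathcal E)=\mathcal L_\xi(\rho\mathcal E)+\rho(\mathcal L_VW^\flat+\iota_Wd\alpha)-\rho'\eta\,\mathsf a+d(\rho\pi).$$
Define
$$\zeta=\langle\alpha_\theta\rangle'd\theta+\langle\alpha_z\rangle'dz-d\phi,\qquad V\phi=\frac{\rho'}{2\rho}\big(|VX|^2-\langle|VX|^2\rangle\big).$$
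Since $V(q+\frac12|VX|^2)=\mathcal E(V)$, the function $q+\frac12|VX|^2$ depends only on $\psi$, modulo the residual.

The form $d\alpha-d\psi\wedge\zeta$ has zero mean, and its derivative along $V$ is $d\mathsf a+(\rho'/2\rho)\,d\psi\wedge d|VX|^2$. Modulo the residual this is $\rho^{-1}d(\rho\mathcal E)$. Thus, modulo the residual,
$$d\alpha=d\psi\wedge\zeta,\qquad\rho'\mathsf a=Q\,d\psi-\rho\mathcal L_V\zeta,$$
where $Q$ is defined by
$$Q\,d\psi=\rho\mathcal L_V\zeta+\rho'\big(\tfrac12d|VX|^2-\zeta(V)d\psi\big).$$
This gives (15).

Adding $g\,d\psi$ to $\zeta$ and $\rho Vg$ to $Q$ changes nothing. At $X_0$, with $c=\langle\alpha_\theta\rangle'(0)$, the form $d\psi\wedge(\zeta-c\,d\theta)$ is smooth, is $O(\delta)$, and vanishes on the axis. Dividing it by $d\psi$ gives the stated comparison.

Away from the axis we use quantities intrinsic to the leaves. Let
$$\mathbf n=\frac{X_\theta\times X_z}{|X_\theta\times X_z|^2},\qquad \hat n=\frac{\nabla\psi}{|\nabla\psi|^2},\qquad \mathsf a_n=V^2X\cdot\mathbf n,\qquad \zeta^\perp=2V\mathbf n\cdot d_TX,$$
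where $T$ denotes restriction to a leaf. With $\xi^\perp$ tangent to the leaves, write
$$\delta X=\eta\mathbf n+DX\,\xi^\perp,\qquad\xi=\eta\hat n+\xi^\perp,\qquad\delta q=\xi^\perp q-\mathsf a_n\eta+\pi.$$
Differentiation gives $\delta j=\operatorname{div}\xi+\operatorname{div}(j\xi^\perp)$ and
$$\delta\mathcal E_T=\mathcal L_V\big((V\xi^\perp)^\flat+\eta\zeta^\perp\big)+d_T\pi+\big[\mathcal L_{\xi^\perp}\mathcal E_T+\iota_{V\xi^\perp}d_T\alpha\big].$$
The bracket is an error without radial derivatives, since $\mathcal L_Vd_T\alpha=d_T\mathcal E_T$. Likewise,
$$\delta(\mathcal E(\hat n))=V(|\mathbf n|^2V\eta)-\zeta^\perp(V\xi^\perp)-\big(\rho'\rho^{-1}\mathsf a_n+Q_1\big)\eta+\rho^{-1}\hat n(\rho\pi),$$
up to $\xi^\perp(\mathcal E(\hat n))$ and bounded multiples of $j$ and of $\mathcal E_T(\nabla_T\eta)$. The coefficient $Q_1$ contains at most one radial derivative of $X$ and $q$, and vanishes on the straight tube.

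Substituting $V\xi^\perp=W-(V\eta)\hat n-\eta[V,\hat n]$ gives (15). We patch the two descriptions within the inner region by a cutoff in $\psi$, which commutes with $V$. $\square$

Let $\mathscr H$ be the Hilbert space of finite-energy pairs $(W,\eta)$ on $\mathcal T$ that have zero mean and satisfy (3). Testing (15) against divergence-free fields gives minus the symmetric form
$$B(\xi,\xi')=\int\rho\big(G(W,W')+\zeta(W)\eta'+\zeta(W')\eta\big)+Q\eta\eta' .$$
A divergence $j_1$ is removed by subtracting the field
$$\big(V^{-1}(j_1-\langle j_1\rangle)\big)V+\Big(\int_0^\psi\langle j_1\rangle\Big)\partial_\psi .$$
Its $W$ is $(j_1-\langle j_1\rangle)V$, which involves no small divisor. So data for (15) with zero tangential mean define a functional on $\mathscr H$. The tangential mean of $\mathcal E$ always vanishes.

A *detector* is a bounded Fourier multiplier $\mathsf L$ from pairs $(W,\eta)$ to functions of $z$, in the coordinates of $Y$. We require it to be supported on $m=\pm1$ and on small bands around $\pm k_0,\dots,\pm k_n$, to be continuous on these bands, and to be nonzero on each neutral wave, including the translation.

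**Lemma 5.2.** *At $X_0$, every detector satisfies $\|\xi\|\le C(\|B\xi\|+\|\mathsf L\xi\|_{L^2})$, with $C$ independent of $\delta$.*

*Proof:* First we estimate the term $\mathcal C$ of (4). Its part near the edge is small, because $\rho/|\rho'|\to0$. So replace its coefficient by a smooth function $g(\psi)$ that vanishes there.

For $m\ne0$, (3) gives $m(W^\theta-W^z)=-\omega(\eta'+W^z)$. Hence
$$\mathcal C_{m,k}=\frac\omega m\int\big(\tfrac12g'|\eta|^2-g\operatorname{Re}W^z\bar\eta\big)\,d\psi .$$
This is at most $C|m|^{-1}\|W^\psi\|\,\|\xi\|$. For every $m$ we also have $|\mathcal C_{m,k}|\le C\|W\|\,\|\eta/r\|$, which is at most $C|\omega|^{-1}\|\xi\|^2$. So $\mathcal C$ is bounded, and is small outside a bounded set of modes.

On a bounded set of modes, $W^\psi$ is obtained from $W$ by radial integration. For $m=0$ the same is true of $\eta/r$. Both maps are compact.

Passing to the coordinates of $Y$ changes $d\theta-dz$ by $O(\delta^3)dz$ and by a bounded, slowly varying multiple of $d\psi$. The latter contributes a multiple of $V(\eta^2)$, which integrates to $O(\delta^3)\|\xi\|^2$. By (4) and Lemma 5.1, there is therefore a cutoff $\chi_0\in C_c^\infty(0,a)$ such that
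$$c\|\xi\|^2\le B(\xi,\xi)+C\|\chi_0W\|^2_{H^{-1}}.\tag{16}$$

Now expand in modes in the coordinates of $Y$. High modes contribute little to the last term of (16), and the zero mode is $O(\delta^3)\|\xi\|$.

On a bounded set of modes, we claim that for each $\epsilon>0$ this term is at most $\epsilon\|\xi\|^2$ plus a multiple of the squares of finitely many functionals. These are $\mathsf L$, the constraints (3) tested against functions in $C_c^\infty(0,a)$, and $B_0$ tested against compactly supported pairs satisfying (3). If not, a sequence of counterexamples with $h\to0$ would have a nonzero weak limit of finite energy that solves the equations of one mode and is annihilated by $\mathsf L$. This contradicts §2.2.

The test pairs depend continuously on $k$. For $m\ne0$ we prescribe $\eta$ and $W^z$, for $m=0$ we prescribe $\eta$ and $W^\theta$, and (3) gives the rest. A change of size $O(\delta^3)$ turns them into elements of $\mathscr H$, because $v-V=O(\delta^3)$.

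By Plancherel's theorem, the functionals therefore have $\ell^2$ norm at most $C_\epsilon(\|B\xi\|+\|\mathsf L\xi\|+\delta\|\xi\|)$. Insert this in (16), and take $\epsilon$ and then $\delta$ small. $\square$

Let $Z_1,\dots,Z_{n+4}\in\mathscr H$ be the variations of $X_0$ under rigid motions and under $\mathbb T$, with their negligible divergences removed. Each $BZ_a$ is negligible.

Choose a bump function $\chi(\psi)$ in the outer region so that the band part of the $m=1$ coefficient of $\int\chi r\eta\,d\psi$ is a detector $\mathsf L_1$. In normal coordinates about $\gamma$, define the analytic functions
$$\Phi_a=\operatorname{Re}\big((\mathsf L_1Z_a)(z)\,re^{i\theta}\big),$$
and set $\phi_a(\xi)=\int\chi\,\Phi_a(X_0)\,\eta$.

**Proposition 5.3.** *The matrix $\phi_a(Z_b)$ has a polynomially bounded inverse. For every functional $\mathfrak f$, the problem*
$$B\xi=\mathfrak f+\sum c_a\phi_a,\qquad\phi_a(\xi)=0$$
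*has a unique solution, with polynomial bounds.*

*Proof:* Let $e=(e_0,\dots,e_n)$, where $e_j$ has spectrum in a small fixed band around $k_j$. Substitute $y'=f+e$ into the series. The part of the residual that is linear in $e$ is a differential expression in $e$, with coefficients depending on $y$. It defines a functional $\mathcal Pe$ on $\mathscr H$.

**Claim 1:** *$\mathcal P=\mathcal P_0+O(\delta)$, where $\mathcal P_0^*$ is a detector.*

*Proof of Claim 1:* The term of degree zero is the one that multiplied the unknown coefficient of $f_j$ in Proposition 3.2. It pairs nontrivially with the neutral wave.

For the other terms, it suffices to write the residual as $\mathcal L_V\varpi+g\,d\psi$, with $\varpi$ and $g$ of size $O(\delta)\|e\|$. For $m=0$, the defects in (9) supply $\varpi$.

For $m\ne0$, the terms of degree at most four have spectrum bounded away from $\omega=0$, if the bands are narrow. This holds up to exponentially small errors, by Lemma 3.1(2) and analyticity in $Z$. The remaining terms are $O(\delta^5)\|e\|$, and $V^{-1}$ costs only $O(\delta^{-3})$ on them. $\square_1$

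Lemma 5.2 now gives
$$\|\xi\|\le C(\|B\xi\|+\|\mathcal P^*\xi\|).\tag{17}$$

**Claim 2:** *For some $C_1$, the spectral subspace of $B$ for $[-\delta^{C_1},\delta^{C_1}]$ has dimension at most $n+4$.*

*Proof of Claim 2:* Otherwise it contains a unit vector $\xi$ such that $e=\mathcal P^*\xi$ is a solvable forcing in Proposition 4.3. The corresponding variation of $X_0$ gives a polynomially bounded $\xi_e\in\mathscr H$, with $B\xi_e-\mathcal Pe$ negligible. Up to a negligible error,
$$\|e\|^2=B(\xi_e,\xi)=O(\delta^{C_1-C}).$$
For large $C_1$ this contradicts (17). $\square_2$

**Claim 3:** *$\|\sum c_aZ_a\|\ge\delta^C|c|$.*

*Proof of Claim 3:* Let $Z$ be the variation generated by a symmetry of $\mathscr L$, with Noether integral $H$. The pairing $\langle\mathcal Pe,Z\rangle$ is the first variation of the action along $Z$, to first order in $e$. By Noether's identity it is $\pm\int dH(e)\,dz$, up to a negligible error, when $e$ is one of the forcings $e_b$ of Proposition 4.3. For these forcings, restricting to the bands and averaging over $\mathbb T$ cause only exponentially small errors.

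Each $dH_a$ is a polynomially bounded combination of the differentials belonging to rigid motions, to $\mathbb T$, and to translation in $z$. The last symmetry only relabels the leaves, and gives $0\in\mathscr H$. The matrix $\int dH_a(e_b)$ has a polynomially bounded inverse. Hence so does $\langle\mathcal Pe_b,Z_a\rangle$. $\square_3$

Thus the $Z_a$ span the spectral subspace of Claim 2, up to negligible errors. On its complement $B$ has a polynomially bounded inverse.

For $Z=\sum c_aZ_a$, Lemma 5.2 applied to $\mathsf L_1$ gives
$$\sum c_a\phi_a(Z)\ge c\|\mathsf L_1Z\|^2-C\delta\|Z\|^2\ge c'\|Z\|^2.$$
Both assertions follow. $\square$

We now solve the modified equations
$$j=0,\qquad\rho\mathcal E=\sum c_a\chi\,\Phi_a(X)\,d\psi,\tag{18}$$
for $U=(X-X_0,q-q_0,c)$. Let $\Psi(U)$ be their residual. The new term is a function of $X$ and $\psi$ times $d\psi$. So Lemma 5.1 holds for $\Psi$, with a bounded multiple of $c$ added to $Q$.

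**Lemma 5.4.** *There are $C$ and $d_0$ with the following property. If $\varsigma\le\delta^C$ and $\|U\|_{d_0}\le\delta^C$, there is a correction $\Delta$ such that, on the strip of width $\varsigma-\epsilon$,*
$$\|\Delta\|_l\le\mathcal K_l\big(\|\Psi\|_{l+d_0}+\|U\|_{l+d_0}\|\Psi\|_{d_0}\big),\qquad\|\Psi+D\Psi\,\Delta\|_0\le\mathcal K_0\|\Psi\|_{d_0}^2,$$
*where $\mathcal K_l=C_l(\delta\epsilon)^{-C_l}\exp\big(h^{1/5}(\delta\epsilon)^{-C}\big)$.*

*Proof:* We solve (15), with the artificial forces, for the data $-\Psi$. The problem of Proposition 5.3 remains invertible when its coefficients are evaluated at $U$ and translated by complex angles in the strip. Its solution depends holomorphically on the translation, and real translations act by conjugation.

So $W$ and $\eta$, and hence $\xi$ and $\pi$, are analytic in the angles with values in weighted $L^2$. Any fixed number of angular derivatives, or of factors $V^{-1}$, now costs a power of $(\delta\epsilon)^{-1}$. It remains to prove radial regularity.

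*Between the axis and the edge.* The tangential equations express the tangential part of $\xi$ through $\eta$, $\pi$ and the data, up to a rotation of each leaf. In the outer region we fix this rotation by $\langle\xi^\perp\rangle=0$. The other two equations then express $\eta'$ and $\pi'$ through angular operators of order at most four. On any closed annulus of the inner region, differentiating them gives the tame estimates.

*At the axis.* Apply $d$ to (15). Apart from $\mathcal L_Vd(\rho W^\flat)$, the derivatives of the unknowns that occur are $d\eta$ and the derivative of $W$ along the vector field dual to $d\psi\wedge\zeta$. That field is a smooth combination of $\partial_\theta$ and $\partial_z$. Also $d\eta$ is controlled by $\xi$, its angular derivatives and its divergence, since in transverse Cartesian coordinates
$$x_i\partial_j\xi_i=(x_i\partial_j-x_j\partial_i)\xi_i+x_j\partial_i\xi_i .$$
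Thus $dW^\flat-\langle dW^\flat\rangle$ is controlled without a radial derivative of the unknowns.

Let $G_0$ be the Euclidean metric. Since $\langle W\rangle=0$, we have $\langle W^\flat\rangle=\langle(G-G_0)W\rangle$. Moreover $G-G_0=O(\delta+r_1)$ in the inner region. So $W$ solves a small perturbation of the Euclidean div–curl system. Interior elliptic estimates gain one derivative at a time, and the usual product estimates make the result tame.

*At the edge.* Put $\varpi=\pi-\mathsf a_n\eta$ and $\mathcal Y=(\eta,\varpi)$. The equations become
$$\eta'=\mathcal A_1\mathcal Y+g_1,\qquad(\rho\varpi)'=\rho(\mathcal A_2\mathcal Y+g_2),$$
where the $g_i$ are bounded and the $\mathcal A_i$ are angular operators of order at most four. Finite energy, and the choice of the constant in the pressure, give $\rho\varpi=0$ at the edge.

Use the norms $|\mathcal Y|_\varsigma=\sum e^{\varsigma(|m|+|k|)}|\mathcal Y_{m,k}|$, and split the frequencies at $C\epsilon^{-1}x^{-1/5}$. Since $\rho\ge cx^2\exp(-x^{-1/5})$,
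$$|\mathcal A_i\mathcal Y|_{\varsigma-\epsilon}\le(\delta\epsilon)^{-C}\big(x^{-4/5}|\mathcal Y|_{\varsigma-\epsilon}+\rho^{1/2}|\mathcal Y|_\varsigma\big).$$
The last term is integrable, by the energy bound. The coefficient of the first has integral less than $1/4$ on $(0,x_0)$, for $x_0=(\delta\epsilon)^{C'}$.

Integrate for $\eta$ from $x_0$ towards the edge, and use $\mathcal H$ for $\varpi$. In the supremum norm with weight $\min(1,\rho/\rho_0)^{1/2}$, the first term is absorbed, uniformly in the constant $\rho_0>0$. This norm is finite by the energy bound and the equations. Letting $\rho_0\to0$ bounds $\mathcal Y$ without a weight.

On $x\ge x_0$ we lose only the factor $1/\rho(x_0)$, which is allowed for in $\mathcal K_l$. The equations and (11) now give the Lipschitz bounds and the bound on $\rho'\delta q/\rho$.

This proves the first estimate. The second follows from Lemma 5.1, after increasing $d_0$. $\square$

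*Proof of the Main Theorem:* Let $\Theta_i=\Theta_0^{(3/2)^i}$ with $\Theta_0=\delta^{-C_2}$, and set
$$U_0=0,\qquad U_{i+1}=U_i+S_i\Delta_i .$$
Here $S_i$ smooths across the inner disc at frequency $\Theta_i$ and commutes with rotations. We restore continuity at $r_1$ by extending the jump into the outer region with a cutoff.

At step $i$ we shrink the strip by $\varsigma_0/(10(i+1)^2)$, where $\varsigma_0=\delta^C$. Since $h=e^{-1/\delta}$, the factor $\mathcal K_l$ is at most $\delta^{-C_l}\exp((i+1)^C)$. For $l$ up to any fixed $l_*$, this is less than $\Theta_i^{1/10}$ if $C_2$ is large.

Lemma 5.4 and the product estimates give
$$1+\|U_{i+1}\|_l\le\Theta_i^{2d_0+1}(1+\|U_i\|_l),\qquad\text{so}\qquad\|U_i\|_l\le\Theta_i^{4d_0+2}.$$
Suppose that $\|\Psi(U_i)\|_0\le\Theta_i^{-20}$. If $l_*$ is large compared with $d_0$, interpolation yields
$$\|\Psi(U_i)\|_{d_0}\le\Theta_i^{-19},\qquad\|\Delta_i\|_{d_0}\le\Theta_i^{-17},\qquad\|(1-S_i)\Delta_i\|_{d_0}\le\Theta_i^{-34}.$$
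Hence $\|\Psi(U_{i+1})\|_0\le\Theta_i^{-30}=\Theta_{i+1}^{-20}$.

The induction starts if $N$ is large, because none of the exponents depends on $N$. The growth bound holds for every $l$, up to a constant, so interpolation gives convergence in every norm. We obtain a solution of (18), analytic on $\mathbb T$, with $U=O(\delta^{C_2})$.

Choose a point of $\mathbb T$ at which the action $\frac12\int\rho|VX|^2$ is largest. By (18), the derivative of the action along a volume-preserving variation is $-\sum c_a\int\chi\Phi_a(X)\eta$. It vanishes along rigid motions and, at this point, along $\mathbb T$.

The matrix of these $n+4$ equations differs from $\phi_a(Z_b)$ by $O(\delta^{C_2-C})$. By Proposition 5.3 it is invertible when $C_2$ is large. So $c=0$, and the residual (2) vanishes.

The map $X$ is smooth near the axis. Away from the axis, rotate each leaf so that the tangential part of $\partial_\psi X$ has mean zero. This does not change $u$. The pair $\partial_\psi(X,q)$ solves the linearized tangential equation of Lemma 5.1 with $\eta=1$ and $\pi=-\rho'q/\rho$. It is therefore expressed through $X$, $q$ and $\rho'/\rho$ by angular operations.

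Repeated differentiation shows that $X$ and $q$ are smooth for $r<a$, and that each derivative is bounded by a power of $1/x$. Being Lipschitz-close to $X_0$, the map $X$ is a bi-Lipschitz embedding isotopic to it. Since $\sqrt\rho$ vanishes to infinite order at the edge, $u$ and $p$ extend smoothly by zero.

The velocity is conjugate to $\sqrt\rho\,V$, which has no zeros for $r<a$ and has irrational slope on each leaf. The identity $d\alpha=d\psi\wedge\zeta$ shows that the vorticity is tangent to the leaves. The flows belonging to the different components have disjoint supports, so their sum solves (1). $\square$

**Remark.** The quantity $\int\rho|VX|^2$ maximized in this proof is twice the kinetic energy. It is maximized only over the finite-dimensional torus $\mathbb T$, and this gives no information about stability.

**Corollary 5.5.** *There is a smooth steady Euler flow on Euclidean $\mathbb R^3$, supported in the unit ball, whose closed flowlines and vortex tubes realize every knot and link type.*

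*Proof:* There are countably many link types. Equation (1) is invariant under translations, dilations, and $(u,p)\mapsto(cu,c^2p)$. Place the flows of the Main Theorem in disjoint balls shrinking to a point, with amplitudes so small that the $i$th has $C^i$ norm below $2^{-i}$. Their sum is smooth and solves (1). $\square$

The construction controls the isotopy class of the support but gives it a very particular shape. This leaves open the following.

**Question:** *Does every tubular neighborhood of a knot in $\mathbb R^3$ contain the support of a smooth steady Euler flow with a closed flowline that is isotopic, within the neighborhood, to that knot?*
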